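# Cycles of hyperplanes and intersection numbers in hyperbolic 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two conjectures on the intersection form of a complete negatively curved $4$-manifold $M$, stated by M. Kapovich in 1992. One is true and the other is false. We show that

- $|\alpha\cdot\beta|\le C\|\alpha\|\|\beta\|$ for all $\alpha,\beta\in H_2(M,\mathbb R)$ if $M$ is hyperbolic,
- surfaces of genus $3$ have unbounded intersection numbers once the curvature may vary, however little,
- for hyperbolic $M$ homotopy equivalent to a closed surface of genus $g$, the largest self-intersection number of the surface has order $g^2$, and
- under a small fixed lower bound on the injectivity radius, this order is $g^{4/3}$,

where $\|\cdot\|$ is the simplicial seminorm and $C$ is an absolute constant. The examples come from a real hyperbolic version of the cycles of bisectors of Anan′in, Grossi, and Gusevskii.

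**Contents.** 1. Introduction. 2. General construction. 3. Series of explicit examples. 4. Upper bounds. 5. Appendix: fillings of bounded density. 6. References.

## 1. Introduction

How large can the intersection number of two surfaces of given genera be in a negatively curved $4$-manifold? Below, $M$ is a complete oriented Riemannian $4$-manifold, *hyperbolic* means of curvature $-1$, and $\|\alpha\|$ is the simplicial seminorm [Gro] of $\alpha\in H_2(M,\mathbb R)$. A *surface* in $M$ is a map from a closed oriented surface. It is *incompressible* if it is injective on $\pi_1$. The class of a surface of genus $g\ge1$ has seminorm at most $4g-4$.

The question goes back to the hyperbolic disc bundles of [GLT] and [Kui]. Kapovich [Kap] bounded the intersection number of two incompressible surfaces in a hyperbolic $M$ by a function of their genera. The explicit estimate mentioned there is exponential. In [Kap, §1.7], he made two conjectures.

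**(H)** For hyperbolic $M$, such a bound holds without incompressibility.

**(P)** If the sectional curvature lies in $[-1,a]$ with $a<0$, there is a bound depending only on the genera and on $a$.

Reznikov obtained a bound for closed $M$ that also depends on $\chi(M)$ (see [Bel, §1]). Belegradek [Bel] proved finiteness theorems for a fixed fundamental group that does not split over virtually nilpotent subgroups. Ho [Ho] bounded the Euler number of certain bundles quadratically in the number of faces of a fundamental domain.

In the other direction, let $M$ be hyperbolic and homotopy equivalent to a surface of genus $g$, and let $\sigma$ generate $H_2(M,\mathbb Z)$. The ratio $|\sigma\cdot\sigma|/(2g-2)$ reaches $3/5$ for disc bundles [ACh]. It tends to $2/\sqrt3$ in a series due to Kuiper (see [Kap, §1.4]). We know of no earlier series in which it is unbounded.

We prove (H) with a bilinear bound (Theorem 4.1.7) and disprove (P) for every $a>-1$, even for incompressible surfaces (Theorem 3.1.1). The bilinear bound has the right order already for manifolds homotopy equivalent to a surface: we construct convex cocompact ones with $|\sigma\cdot\sigma|=g^2/1024+O(g)$ (Theorem 3.2.1). Such examples need short loops. With the injectivity radius bounded below, the exact order is $g^{4/3}$ (Theorems 3.3.1 and 4.2.1). We do not claim that these manifolds are disc bundles.

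**Outline of the general construction.** In [AGG], a polyhedron is bounded by a cycle of segments of bisectors, and each segment is identified with itself by the reflection in its middle slice. The gluing closes up under two conditions, one on the total angle and one on the holonomy of a slice. The Euler number is then read at infinity from a meridional curve. We use this scheme with hyperplanes in place of bisectors. It was carried over to real hyperbolic space in [ACh]. Necklaces of spheres and their self-linking numbers appear already in [GLT] and [Kui] (see also [Luo]).

We place several cycles in the quotient of hyperbolic space by an elementary group. Intersection numbers become linking numbers in the ideal boundary of this quotient, while the genus counts only the faces. In $\mathbb R^3$, a lattice polygon of length $n$ can have self-linking of order $n^{4/3}$. This is the four-thirds law of [Buc] and [CKS]. In $T^2\times\mathbb R$, the order is $n^2$. If the shape of $T^2$ may vary slowly, there is no bound at all.

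**Some notation.** We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants are absolute, except in Subsection 4.2.

## 2. General construction

This section turns necklaces of balls into complete manifolds and expresses intersection numbers as linking numbers.

### 2.1. Cycles of hyperplanes

**2.1.1.** Let $\mathbb H$ be real hyperbolic $4$-space, with ideal boundary $\mathbb R^3\cup\{\infty\}$. Planes, hyperplanes, and half-spaces include their ideal points. Let $E$ be one of the following groups:

- the trivial group;
- the group generated by an orientation-preserving similarity of $\mathbb R^3$ of ratio different from $1$;
- a rank two lattice of horizontal translations of $\mathbb R^3$.

Let $\Omega$ be its domain of discontinuity, and put $X:=(\mathbb H\cup\Omega)/E$ and $Y:=\Omega/E$. Thus $X$ is $B^4$, $S^1\times B^3$, or $T^2\times\mathbb R\times[0,\infty)$. In each case $H_1(Y)\to H_1(X)$ is an isomorphism. Disjoint null-homologous $1$-cycles in $Y$ have a linking number, denoted by $\operatorname{lk}$.

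**2.1.2.** Let $n\ge4$ be even. A *necklace of length* $n$ is a cyclic sequence of closed round balls $B_1,\dots,B_n$ embedded in $Y$, such that nonconsecutive balls are disjoint and consecutive ones overlap in a single lens.

Each $B_i$ is the ideal boundary of a half-space embedded in $X$. Let $H_i$ be its bounding hyperplane. The plane $S_i:=H_{i-1}\cap H_i$ is a *slice*. Denote by $\vartheta_i$ the dihedral angle along $S_i$ of the region outside both half-spaces.

Since $B_{i-1}\cap B_{i+1}=\varnothing$, the slices $S_i$ and $S_{i+1}$ are ultraparallel in $H_i$. The part $F_i$ of $H_i$ between them is a *face*. Let $R_i$ be the half-turn about the plane of $H_i$ midway between $S_i$ and $S_{i+1}$. It preserves orientation, maps $F_i$ to itself, exchanges $S_i$ and $S_{i+1}$, and exchanges the two sides of $H_i$.

**Definition 2.1.3.** The *holonomy* of a necklace is the map $R_n\dots R_1:S_1\to S_1$. A necklace is a *cycle* if its holonomy is the identity and $\vartheta_1+\dots+\vartheta_n=2\pi$.

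**2.1.4. Meridional curves.** Consider the half-planes of $H_i$ bounded by the common perpendicular of $S_i$ and $S_{i+1}$. They cut the annulus $F_i\cap Y$ into circular arcs, and $R_i$ maps each arc to itself, reversing it. In a cycle, these arcs join into pairwise disjoint closed curves of $n$ arcs each. We call them *meridional curves*.

### 2.2. Gluing. Intersection numbers

**2.2.1.** Take finitely many disjoint cycles. Let $Q$ be the closure in $X$ of the complement of their half-spaces. Its interior is the quotient of a convex set by $E$, so $Q\to X$ is a homotopy equivalence. Define
$$N:=Q\times\{0,1\}\big/\sim,\qquad(x,0)\sim(R_ix,1)\quad\text{for }x\in F_i,$$
where $F_i$ runs over the faces of all the cycles. Denote by $N_j$ the image in $N$ of the faces of the $j$th cycle.

**Proposition 2.2.2.** *The space $N$ is an oriented manifold with boundary, and its interior $M$ is a complete hyperbolic manifold. If $X$ is compact, then $M$ is convex cocompact.*

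**Proof.** We exhibit charts with values in the closed ball $\overline{\mathbb H}$. At a point of $F_i$ outside the slices, the isometry $R_i$ provides a chart.

Let $x\in S_1$. Since $n$ is even and the holonomy is trivial, the class of $(x,0)$ consists of the $n$ points $(x,0),(R_1x,1),(R_2R_1x,0),\dots$. Their neighbourhoods develop into consecutive wedges around $S_1$, with angles $\vartheta_1,\dots,\vartheta_n$. The return map preserves orientation, fixes $S_1$ pointwise, and turns through $2\pi$ about $S_1$. So it is the identity, and the wedges form a chart. This applies to ideal points as well.

Consider a half-open path of finite length in $M$. If it accumulates at a point of the compact set $\bigcup N_j$, the chart at that point shows that the point is not ideal and that the path converges to it. Otherwise the path eventually stays in one copy of $Q$, and it converges because the interior of $X$ is complete. Hence $M=\mathbb H/\Gamma$.

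The developing map of $N$ is a local homeomorphism that is bijective on interiors, so it is an embedding. If $X$ is compact, then $\Gamma$ acts properly and cocompactly on the union of $\mathbb H$ with an open part of the ideal boundary. Thus $\Gamma$ is convex cocompact. ∎

**2.2.3. Spanning surfaces.** Let $A$ be an oriented disc or annulus. A map $f:A\to Q$ is *spanning* if it sends the interior to the interior and sends the boundary circles homeomorphically onto meridional curves of distinct cycles.

The identifications in 2.2.1 glue two copies of $A$ into a closed surface $\Sigma_f\to N$. They reverse every boundary arc, so the orientation of $A$, taken on both copies, orients $\Sigma_f$. Denote its class by $\sigma_f$.

A meridional curve with $n$ arcs maps onto a graph in $\Sigma_f$ with two vertices and $n$ edges. So, if the cycles met by $\partial f$ have total length $n_f$, then $\chi(\Sigma_f)=4-n_f$. The genus of $\Sigma_f$ is therefore $n_f/2-1$.

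**Proposition 2.2.4.** *Let $f$ and $f'$ be spanning maps.*

1. *If $\partial f$ and $\partial f'$ are disjoint, then $\sigma_f\cdot\sigma_{f'}=\pm2\operatorname{lk}(\partial f,\partial f')$.*
2. *If $f$ is a homotopy equivalence and $\partial f$ meets every cycle, then $\Sigma_f\to N$ is a homotopy equivalence.*
3. *If $A$ is an annulus and the meridional curves of all the cycles are essential in $X$, then $\Sigma_f$ is incompressible.*

**Proof.** The gluing preserves every meridional curve. So the surfaces in (1) meet only in the interiors of the two copies of $Q$, and each copy contributes the intersection number of $f$ and $f'$ in $X$. A closed $2$-cycle in $X$ either bounds or can be pushed up the cusp, so it has zero intersection with $f'$. We may therefore replace $f$ by a $2$-chain in $Y$ bounded by $\partial f$, pushed slightly into $X$. This gives (1).

The space $N$ is obtained by attaching two copies of $Q$ to the sets $N_j$ along the solid tori $\bigcup F_i$. Faces and slices are contractible. Hence a meridional curve is homotopy equivalent to its solid torus, and its image graph is homotopy equivalent to $N_j$, by the inclusions. The gluing lemma for homotopy equivalences gives (2).

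A meridional curve runs once over each edge of its graph, so it is essential in $N_j$. In case (3), the decomposition of $N$ therefore presents $\pi_1N$ as the fundamental group of a graph of groups. The decomposition of $\Sigma_f$ lies over a subgraph, with the same edge groups and with subgroups of the vertex groups. Reduced words remain reduced, which proves (3). ∎

**Remark 2.2.5.** The hyperbolic structure is needed only near the half-spaces. So the construction applies to $X=T^2\times\mathbb R\times[0,\infty)$ with any complete metric on the interior, provided that each cycle lies, with its half-spaces, in a region isometric to a standard one by an automorphism of $T^2$ and a translation of $\mathbb R$. Then $M$ is complete, it is hyperbolic near the $N_j$, and Proposition 2.2.4 holds.

### 2.3. Cycles strung on polygons

For the necklaces below, the holonomy can be read off from the centres of the balls.

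**2.3.1.** Lift a necklace to $\mathbb R^3$ and let $p_i$ be the centre of $B_i$. The necklace is *strung* if, for each $i$, one of the following holds:

- the point $p_i$ lies on the segment $[p_{i-1},p_{i+1}]$;
- the balls $B_{i-1}$ and $B_{i+1}$ have equal radii, and their centres are equidistant from $p_i$.

Let $t_i$ be the direction from $p_{i-1}$ to $p_i$. The ideal circle of $S_i$ is identified with the circle of unit vectors orthogonal to $t_i$. The *transport* at $p_i$ is the rotation about $t_i\times t_{i+1}$ that takes $t_i$ to $t_{i+1}$. It is the identity if $t_i=t_{i+1}$.

**Lemma 2.3.2.** *In a strung necklace, $R_i:S_i\to S_{i+1}$ acts on ideal circles as the transport at $p_i$.*

**Proof.** In the first case, the arcs of 2.1.4 are Euclidean meridians of $\partial B_i$ about the line of centres, and the claim follows.

In the second case, let $m_i$ be the Euclidean reflection exchanging $B_{i-1}$ and $B_{i+1}$. It induces a reflection of $H_i$ that exchanges $S_i$ and $S_{i+1}$, so $m_i=R_i$ on $H_i$. Its linear part fixes $t_i\times t_{i+1}$ and sends $t_i$ to $-t_{i+1}$. Composing it with the reflection in $t_{i+1}^\perp$ gives the transport and does not change it on $t_i^\perp$. ∎

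**2.3.3. Lattice polygons.** Let $E$ be trivial or equal to $(16\mathbb Z)^2\times\{0\}$. A *lattice polygon* is a simple closed path of unit edges in $\mathbb Z^3/E$. It is *sparse* if nonconsecutive vertices are at distance at least $\sqrt2$.

Given a sparse polygon of length $n\ge6$, centre at its vertices balls of radius
$$\rho_n:=\frac1{2\cos(\pi/n)}\le\frac1{\sqrt3}.$$
They form a strung necklace with all angles equal to $2\pi/n$. It is a cycle if the total transport along the polygon is trivial.

For a null-homologous lattice $1$-cycle $L$, put
$$\operatorname{sl}(L):=\operatorname{lk}(L,L+d),\qquad d\in(0,1)^3.$$
This does not depend on $d$.

**Lemma 2.3.4.** *Let $L$ be a null-homologous union of oriented sparse polygons, of total length $n$, whose necklaces are disjoint cycles. Let $b$ and $b'$ be disjoint systems of meridional curves, one curve for each polygon, oriented along $L$. Then $\operatorname{lk}(b,b')=\operatorname{sl}(L)+O(n)$.*

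**Proof.** The midpoints of the edges of $L$ are the centres of the ideal circles of the slices. Join them to $b$ by radii. This splits $b-L$ into $n$ loops. The $i$th loop lies in $B_i$ and meets $\partial B_i$ only along $b$, so its cone from $p_i$ misses $b'$. Hence $\operatorname{lk}(b,b')=\operatorname{lk}(L,b')$.

For small generic $d$, the cycle $b'-(L+d)$ splits in the same way into $n$ loops disjoint from $L$. The $i$th loop lies in $B_i$ and consists of a circular arc and four segments. Since $L\cap B_i$ consists of two segments, a generic cone over this loop inside $B_i$ meets $L$ in $O(1)$ points. ∎

## 3. Series of explicit examples

We apply Section 2 three times: to four straight necklaces, to a long and a short necklace around a closed geodesic, and to a single necklace in $\mathbb R^3$.

### 3.1. Pinched curvature

As in [GTh], the metric is changed slowly over a wide region, so that the curvature stays close to $-1$.

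**Theorem 3.1.1.** *For every $a\in(-1,0)$ and every integer $k\ge1$, there is a complete oriented $4$-manifold with sectional curvature in $[-1,a]$ that contains two incompressible surfaces of genus $3$ with intersection number $2k$. In particular, (P) is false.*

**Proof.** Let $T^2:=\mathbb R^2/(4\mathbb Z)^2$, with coordinates $u_1,u_2$. Let $(r,h)$ be coordinates on the hyperbolic upper half-plane. Fix $\tau\ge1$ and choose $R$ so large that the half-discs
$$D_j:=\{(r-jR)^2+h^2\le1\},\qquad j=1,2,3,4,$$
are more than $2\tau$ apart. Let $d_j$ be the signed distance from the geodesic bounding $D_j$, negative inside $D_j$. Its gradient and Hessian have norm at most $1$.

Fix a smooth function $\xi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$\psi:=k\,\xi(d_2/\tau)+k\,\xi(d_4/\tau).$$
Then $\psi=0$ on $D_1\cup D_3$, $\psi=k$ on $D_2\cup D_4$, and $|\nabla\psi|+|\nabla^2\psi|\lesssim k/\tau$. Give the interior of $X=T^2\times\mathbb R\times[0,\infty)$ the metric
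$$h^{-2}\big(du_1^2+(du_2-\psi\,du_1)^2+dr^2+dh^2\big).$$
It is bi-Lipschitz to the hyperbolic metric, hence complete.

Near a point $p$, replace $u_2$ by $u_2-\psi(p)u_1$ and rescale all coordinates so that $h(p)=1$. The $2$-jet of the metric at $p$ then differs from that of the hyperbolic metric by $O(k/\tau)$. So the sectional curvature tends uniformly to $-1$ as $\tau\to\infty$.

In the standard block $T^2\times\{r^2+h^2\le1\}$, take the four balls of radius $1/\sqrt2$ centred at the integer points of the circle $u_2=r=h=0$. Consecutive spheres are orthogonal and nonconsecutive balls are disjoint. By Lemma 2.3.2, they form a cycle.

Each block $T^2\times D_j$ is isometric to the standard one. For odd $j$ we use the identity of $T^2$, and for even $j$ the automorphism $(u_1,u_2)\mapsto(u_1,u_2-ku_1)$. We get four cycles. Their meridional curves $b_1,\dots,b_4$ represent the classes $(1,0),(1,k),(1,0),(1,k)$ in $H_1(T^2)$. Glue $M$ as in Remark 2.2.5.

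Take spanning annuli $f$ and $f'$ with $\partial f=b_1-b_3$ and $\partial f'=b_2-b_4$. The surfaces $\Sigma_f$ and $\Sigma_{f'}$ have genus $3$ and are incompressible by Proposition 2.2.4.

In $T^2\times\mathbb R$, the cycle $b_1-b_3$ bounds an annulus that misses $b_4$ and is a cylinder over a $(1,0)$-curve near the level of $b_2$. It meets $b_2$ algebraically $\pm k$ times. Hence $\sigma_f\cdot\sigma_{f'}=2k$ for suitable orientations. It remains to take $\tau$ large and to rescale the metric. ∎

### 3.2. Quadratic growth

We first draw two polygons in $T^2\times\mathbb R$. Then we move them to the boundary of $S^1\times B^3$. For this we use Jørgensen's observation [Jor] that cyclic loxodromic groups can approximate a rank two lattice.

**Theorem 3.2.1.** *For every $g\ge83$, there is a convex cocompact hyperbolic $4$-manifold, homotopy equivalent to a closed oriented surface of genus $g$, with*
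$$|\sigma\cdot\sigma|=\frac{g^2}{1024}+O(g).$$

The proof is given at the end of this subsection.

**3.2.2. Two polygons.** Write $g=64m+19+j$ with $m\ge1$ and $0\le j<64$. Let $E_0:=(16\mathbb Z)^2\times\{0\}$. Denote by $x,y,z$ the steps of length $4$ in the coordinate directions, and by $\bar x,\bar y,\bar z$ the opposite steps. Starting at the origin, follow the word
$$(xzx)^{2m}\,(yzy)^{2m}\,(\bar xz\bar x)^{2m}\,(\bar yz\bar y)^{2m}\ \bar y\,x\,\bar z^{\,8m}\,x^3\,y.$$
Lengthen both the first ascending side and the descending side by $j$. The path ends at $(16,0,0)$, so it defines a closed path $K$ in $\mathbb R^3/E_0$, of length $n=128m+24+2j$.

The first four factors are ascending *staircases*. They lie over the two coordinate circles of the torus, and each goes $m$ times around its circle. The descending side lies over the point $(4,-4)$, which is off these circles. At each height, the horizontal sides of $K$ form an arc of at most five steps, which is embedded. Hence $K$ is a sparse polygon.

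Let $K'$ be the polygon of length $16$ that follows $x^4$ from $(0,8,0)$. It is homologous to $K$ and lies at distance at least $4$ from it.

The two sides adjacent to any vertical side of $K$ have the same direction. Take the horizontal left normal on each horizontal side, and extend it constantly along the vertical sides. This field is preserved by transport. Thus $K$ and $K'$ give two disjoint cycles.

**Lemma 3.2.3.** $|\operatorname{sl}(K-K')|=2m^2+O(m)$.

**Proof.** Put $L:=K-K'$. Lower $L$ vertically to height $-1$ and fill it in the torus at that height. Intersect the resulting chain with $L+d$. We see that $\operatorname{sl}(L)$ is a signed count of pairs $(e,e')$ of horizontal unit edges such that $e$ is higher than $e'$ and the projections of $e$ and $e'+d$ cross.

Only $O(1)$ horizontal edges lie outside the staircases, and they contribute $O(m)$. Edges of one staircase are parallel and contribute nothing. An edge of a later staircase is higher than an edge of an earlier one, with $O(1)$ exceptions.

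The staircases project to cycles in the classes $c_1=(m,0)$, $c_2=(0,m)$, $c_3=-c_1$, and $c_4=-c_2$. So, up to sign and $O(m)$, the count is $\sum_{i>i'}\det(c_i,c_{i'})=-2m^2$. ∎

**Proof of Theorem 3.2.1.** Write $\mathbb R^3=\mathbb C\times\mathbb R$. For a large integer $q$, put
$$\kappa:=\frac{\pi\sqrt{-1}}{8(q+\sqrt{-1})},\qquad\lambda:=|e^{16\kappa}|>1,$$
$$\gamma(\zeta,t):=\big(e^{16\kappa}(\zeta+\kappa^{-1})-\kappa^{-1},\ \lambda t\big),\qquad\Psi(\zeta,t):=\big(\kappa^{-1}(e^{\kappa\zeta}-1),\ |e^{\kappa\zeta}|\,t\big).$$
Let $E:=\langle\gamma\rangle$. The map $\Psi$ is invariant under the translation by $16(q+\sqrt{-1})$ and carries the translation by $16$ to $\gamma$. It therefore induces an embedding of $\mathbb R^3/E_0$ in $Y=\Omega/E$. As $q\to\infty$, the map $\Psi$ tends to the identity, and $\gamma$ to the translation by $16$, smoothly on compact sets.

Lift the necklace of $K$ to balls $B_0,B_1,\dots$ with $p_0=0$. Keep $B_0,\dots,B_{n-4}$ and impose $B_{i+n}:=\gamma B_i$. The three missing balls are centred on the segment $[p_{n-4},\gamma p_0]$, which lies at height $0$:

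- $B_{n-3}$ has radius $\rho_n$, and its centre is at distance $1$ from $p_{n-4}$;
- $B_{n-1}$ has radius $\lambda\rho_n$, and its centre is at distance $\lambda$ from $\gamma p_0$;
- $B_{n-2}$ is centred at the midpoint, and its two angles add up to $4\pi/n$.

The last sum is continuous and strictly increasing in the radius near $\rho_n$. So the required radius exists for large $q$ and tends to $\rho_n$. Treat $K'$ in the same way.

The new balls, pulled back by $\Psi$, converge to the old ones in $\mathbb R^3/E_0$. For large $q$, they therefore form two disjoint necklaces in $Y$. Both are strung and have total angle $2\pi$. The horizontal left normal is still preserved by transport, and its direction is preserved by $\gamma$. By Lemma 2.3.2, both necklaces are cycles.

Their meridional curves represent the generator $\gamma$ of $\pi_1Q$. So a spanning annulus exists and is a homotopy equivalence. By Propositions 2.2.2 and 2.2.4, $M$ is convex cocompact and homotopy equivalent to a surface of genus $(n+16)/2-1=g$.

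Take two spanning annuli with disjoint boundaries $b$ and $b'$. Both give $\pm\sigma$, so $|\sigma\cdot\sigma|=2|\operatorname{lk}(b,b')|$. These curves are null-homologous already in $\mathbb R^3/E_0$, and we can choose them to converge there to disjoint meridional curves of the lattice cycles. For large $q$, Lemmas 2.3.4 and 3.2.3 give $|\sigma\cdot\sigma|=4m^2+O(m)$. ∎

### 3.3. Examples without short loops

Here $E$ is trivial and there is a single cycle.

**Theorem 3.3.1.** *For all large $g$, there is a convex cocompact hyperbolic $4$-manifold, homotopy equivalent to a closed oriented surface of genus $g$, with injectivity radius at least $1/16$ and $|\sigma\cdot\sigma|\gtrsim g^{4/3}$.*

**Lemma 3.3.2.** *For all large even $n$, there is a sparse polygon $K$ of length $n$ in $\mathbb Z^3$ with trivial transport and $|\operatorname{sl}(K)|\gtrsim n^{4/3}$.*

**Proof.** We start with two linked bundles of loops (compare with [Buc] and [CKS]). For $1\le i,j\le m$, let $U_{ij}$ and $V_{ij}$ be the boundaries of the rectangles
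$$[-m-i,m+i]^2\times\{j\},\qquad[m+1-i,2m+i]\times\{j\}\times[1-i,m+i].$$
Orient each family coherently. Every $U$ links every $V$ once, with the same sign, and all other linking and self-linking numbers vanish. So their union $L$ has length $O(m^3)$ and $|\operatorname{sl}(L)|=2m^4$.

Scaling does not change $\operatorname{sl}$. A unit lattice square meets the shifted lattice graph in one point. Hence, if two embedded lattice cycles differ by the boundary of $k$ unit squares, their values of $\operatorname{sl}$ differ by at most $2k$.

List the loops so that consecutive ones contain adjacent lattice points, with no point used twice. We pass from one family to the other at $(m+1,1,1)\in U_{11}$ and $(m,1,1)\in V_{11}$. Scale by a large absolute constant. Join consecutive loops by lattice bands of bounded size along the segments between the chosen points, with a half-twist where the orientations require it. We get a polygon of length $O(m^3)$, and $\operatorname{sl}$ changes by $O(m^2)$.

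The total transport is a rotation by a multiple of $\pi/2$. Let $x,y,z$ now denote unit steps. The transport along $xyzx\bar yx\bar zx$ sends the direction $y$ to $z$ and $z$ to $\bar y$. Substituting this word for $x^4$ at most three times, we make the total transport trivial. Scaling by $2$ makes the polygon sparse.

Choose $m\asymp n^{1/3}$ so that the length is now at most $n$. On an unaltered stretch of the top side of $V_{mm}$, replace $x^2$ by $z^jx^2\bar z^j$ so as to reach length $n$. This keeps the transport trivial and the polygon sparse, and it changes $\operatorname{sl}$ by $O(n)$. ∎

**Lemma 3.3.3.** *The manifold $\mathbb H/\Gamma$ glued from the cycle of a sparse polygon in $\mathbb Z^3$ has injectivity radius at least $1/16$.*

**Proof.** The space $\mathbb H$ is tiled by copies of the convex polyhedron $Q\cap\mathbb H$, and $\Gamma$ permutes the tiles freely. Call the hyperplanes of the faces of a tile its *walls*. Nonconsecutive walls are at distance at least $\operatorname{arccosh}2>1$.

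In the notation of Lemma 2.3.2, $R_i$ is the product of $m_i$ and the reflection in $H_i$. So, if two tiles share a face, the reflection in that face exchanges their walls adjacent to it.

Let $p$ be interior to a tile $P$. At most two walls of $P$ are within $1/2$ of $p$, and if there are two, they are consecutive. Choose a slice $S$ of $P$ that lies in all these walls. We claim that every tile meeting the open ball $B(p,1/4)$ is one of the $n$ tiles around $S$.

Let a generic segment from $p$ inside this ball cross the faces $\Phi_1,\dots,\Phi_k$ in turn. The faces $\Phi_i$ and $\Phi_{i+1}$ belong to one tile and are less than $1/4$ apart, so they share a slice $T_i$.

Suppose that $T_{i-1}\ne T_i$. Reflecting in $\Phi_i$, we see that the crossing point on $\Phi_i$ is within $1/4$ of two nonconsecutive walls of one tile. This is impossible, so all the $T_i$ coincide. Reflecting in $\Phi_1$ shows that both walls of $P$ through $T_1$ are within $1/2$ of $p$. So $T_1=S$. If $k=1$, then $\Phi_1\supset S$ by the choice of $S$. This proves the claim.

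Suppose that some $1\ne\gamma\in\Gamma$ moves a point by less than $1/8$. We may take this point to be $p$. Then $\gamma^{-1}P,P,\gamma P,\gamma^2P$ all lie around $S$. So $P,\gamma P,\gamma^2P$ contain $\gamma S$ as well. Three distinct tiles around $S$ intersect only in $S$, whence $\gamma S=S$. Then $\gamma$ permutes the $n$ tiles around $S$ and has finite order, which is impossible. ∎

**Proof of Theorem 3.3.1.** Take $n=2g+2$ in Lemma 3.3.2. Apply Propositions 2.2.2 and 2.2.4 with two spanning discs, and then Lemmas 2.3.4 and 3.3.3. ∎

## 4. Upper bounds

This section shows that the orders of growth in Theorems 3.2.1 and 3.3.1 cannot be exceeded. Here $M=\mathbb H/\Gamma$ is hyperbolic.

### 4.1. The bilinear bound

Away from the thin part, an intersection number is bounded by a product of areas (compare with the norm estimates in dimension three in [BDu]). We move one of the two classes out of the thin part. Its area may become very large, but its area in each small ball stays under control.

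**4.1.1.** From now on, chains and cycles are real normal currents with compact support [Fed]. We denote by $\mu_Z$ the mass measure of $Z$ and by $\mathbf M(Z)$ its total mass. A geodesic triangle has area less than $\pi$. So, by straightening [Gro], the infimum of the masses of the cycles in a class $\alpha$ is at most $\pi\|\alpha\|$.

**Lemma 4.1.2.** *Let $Z$ and $Z'$ be $2$-cycles. Suppose that the injectivity radius exceeds $\delta$ on the support of $Z'$. Then*
$$|Z\cdot Z'|\le C(\delta)\int\mu_{Z'}\big(B(p,\delta)\big)\,d\mu_Z(p).$$

**Proof.** Take an $\mathrm{SO}(4)$-equivariant Thom form of $\mathbb R^4$ supported in the open $\delta$-ball [MQu]. With the Levi-Civita connection, it gives a Thom form on $TM$ that is locally the same for all $M$.

The map $(p',v)\mapsto(\exp_{p'}v,p')$ is a local diffeomorphism $TM\to M\times M$ and is proper on the support of this form. The push-forward $\Theta$ is a closed form dual to the diagonal. So $Z\cdot Z'=\pm(Z\times Z')(\Theta)$.

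If $p'$ is in the support of $Z'$, at most one preimage of $(p,p')$ contributes to $\Theta$. None does if $\operatorname{dist}(p,p')\ge\delta$. ∎

**4.1.3. Elementary subgroups.** Let $E\ne1$ be a maximal elementary subgroup of $\Gamma$. Let $Y$ be the quotient of its domain of discontinuity. We give $Y$ a metric $\mathbf g$ and a positive function $s$. By Bieberbach's theorems [Rat], there are two cases.

*The group $E$ is not cyclic.* Then $Y=\mathbb R^3/E$, and $\mathbf g$ is the flat metric. The translations in $E$ form a subgroup of rank $2$ or $3$ and of index at most $6$. Let $s$ be the least length of a nonzero translation in $E$.

*The group $E$ is cyclic.* Its generator is a screw motion of $\mathbb R^2\times\mathbb R$ if it is parabolic, and of $S^2\times\mathbb R$ if it is loxodromic. Let $l>0$ be the shift and $\theta\in[-\pi,\pi]$ the angle. Then
$$\mathbf g=dr^2+a^2d\varphi^2+dz^2,\qquad(\varphi,z)\in\mathbb R^2/\Lambda,\qquad\Lambda:=\mathbb Z(2\pi,0)+\mathbb Z(\theta,l).\tag{4.1.4}$$
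Here $a=r\in[0,\infty)$ in the parabolic case, and $a=\sin r$ with $r\in[0,\pi]$ in the loxodromic case. The level $T_r$ is a flat torus of area $2\pi al$. Put
$$s:=\min\big\{\sqrt{a^2\varphi^2+z^2}\ \big|\ (\varphi,z)\in\Lambda,\ z\ne0\big\}.$$
The minimum is attained with $|\varphi|\le\pi$. So $s$ is $\pi$-Lipschitz and $l\le s\le l+\pi a$. Moreover, as functions of $a$,
$$s\text{ is nondecreasing},\qquad s/a\text{ is nonincreasing},\qquad s^2\le8al\ \text{ for }a\ge l.\tag{4.1.5}$$
Indeed, for $a\ge l$ the vector $(\theta,l)$ is shorter than $(2\pi,0)$, so $s$ is the systole of $T_r$. The squared systole of a flat torus is at most $2/\sqrt3$ times its area.

In both cases, put $\hat{\mathbf g}:=s^{-2}\mathbf g$. The *density* of a chain in $Y$ is the supremum of its $\hat{\mathbf g}$-masses in $\hat{\mathbf g}$-balls of radius $1$.

**Lemma 4.1.6** [Appendix, Subsection 5.2]. *Assume that $l\le1/8$ if $E$ is loxodromic. Every null-homologous $1$-cycle in $Y$ of $\hat{\mathbf g}$-mass $L$ bounds a $2$-chain of density $O(L)$.*

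**Theorem 4.1.7.** *There is an absolute constant $C$ such that*
$$|\alpha\cdot\beta|\le C\|\alpha\|\|\beta\|$$
*for every complete oriented hyperbolic $4$-manifold $M$ and all $\alpha,\beta\in H_2(M,\mathbb R)$. In particular, (H) is true.*

**Proof.** Let $\varepsilon_0$ be a Margulis constant. For each $E$, take the points moved less than $\varepsilon_0$ by some nontrivial element of $E$, modulo $E$. By the Margulis lemma [Rat], these *Margulis regions* embed in $M$ and are disjoint for nonconjugate $E$. Elements outside $E$ move such points by at least $\varepsilon_0$.

We use coordinates $(y,h)$ on $\mathbb H/E$, with $y\in Y$. In the parabolic case, $h$ is the height in the upper half-space. In the loxodromic case, $h:=e^{-\rho}$, where $\rho$ is the distance from the axis, and we assume $\rho\ge1$ and $l\le1/8$. The hyperbolic metric is uniformly bi-Lipschitz to $h^{-2}(\mathbf g+dh^2)$. The least displacement $D$ of $(y,h)$ under $E\setminus\{1\}$ satisfies
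$$\sinh(D/2)\asymp s(y)/h.\tag{4.1.8}$$
In the parabolic case, this holds because the displacement $D_\gamma$ under $\gamma$ satisfies $2\sinh(D_\gamma/2)=|y-\gamma y|/h$. In the loxodromic case, it follows from $s\le1$ and
$$\sinh^2(D_\gamma/2)=\cosh^2\!\rho\,\sinh^2(z/2)+a^2\sinh^2\!\rho\,\sin^2(\varphi/2),$$
where $\gamma$ has angle $\varphi$ and shift $z$.

Fix $\lambda$ such that $h\ge\lambda s$ implies $D<\varepsilon_0/2$. Then fix $l_0\le1/8$ with $3\lambda\sqrt{8l_0}<e^{-1}$. Consider only those $E$ that are parabolic or have $l\le l_0$. For $t\in[\lambda,2\lambda]$, let $W_E(t)\subset M$ be the set $\{h>ts\}$, including the axis if there is one. It lies in the Margulis region of $E$.

Since $s$ is $\pi$-Lipschitz, the function $\log(h/s)$ is uniformly Lipschitz where $h\le3\lambda s$. For the same reason, the projection $\partial W_E(t)\to(Y,\hat{\mathbf g})$ is uniformly bi-Lipschitz for the path metrics. Together with (4.1.8), this gives an absolute $\delta>0$ with two properties:

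- the injectivity radius exceeds $\delta$ outside the sets $W_E(2\lambda)$;
- points of $\partial W_E(t)$ less than $2\delta$ apart in $M$ project to points less than $1$ apart in $(Y,\hat{\mathbf g})$.

Let $Z$ and $Z'$ be cycles in $\alpha$ and $\beta$. By the slicing theorem [Fed, 4.2.1], for each $E$ there is $t\in[\lambda,2\lambda]$ such that the restriction $Z'_E$ of $Z'$ to $W_E(t)$ satisfies
$$\mathbf M(\partial Z'_E)\lesssim\mu_{Z'}\big(W_E(\lambda)\big).$$
Only finitely many $Z'_E$ are nonzero. The inclusion of $\partial W_E(t)$ in the closure of $W_E(t)$ is an isomorphism on $H_1$. So $\partial Z'_E$ is null-homologous in $\partial W_E(t)$. Fill it there by a chain $U_E$ from Lemma 4.1.6, and put
$$Z'':=Z'-\sum_E(Z'_E-U_E).$$

The cycle $Z'_E-U_E$ has zero intersection with $Z$. Indeed, in a tube it bounds, and in a cusp it can be pushed out of any compact set. Hence $\alpha\cdot\beta=Z\cdot Z''$.

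The cycle $Z''$ avoids the sets $W_E(2\lambda)$, and its mass in any $\delta$-ball is $O\big(\mathbf M(Z')\big)$. By Lemma 4.1.2, $|\alpha\cdot\beta|\lesssim\mathbf M(Z)\mathbf M(Z')$. The theorem follows from 4.1.1. ∎

### 4.2. The four-thirds bound

In this subsection, the constants depend on $\varepsilon$.

**Theorem 4.2.1.** *Let $M$ be a hyperbolic $4$-manifold with injectivity radius at least $\varepsilon$, homotopy equivalent to a closed oriented surface of genus $g\ge2$. Then $|\sigma\cdot\sigma|\le C(\varepsilon)g^{4/3}$.*

By [DTh], every isometric action of a closed surface group on $\mathbb H$ receives an equivariant $1$-Lipschitz map from some Fuchsian action on the hyperbolic plane. So there are a closed hyperbolic surface $\Sigma$ and a $1$-Lipschitz homotopy equivalence $f:\Sigma\to M$. Let $\nu$ be the image of the area measure of $\Sigma$. It dominates the mass measure of the cycle $f_*[\Sigma]$.

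**Lemma 4.2.2.** *A union of $k$ unit balls in $M$ has $\nu$-measure $O(g^{2/3}k^{1/3})$.*

**Proof.** Let $U$ be the set of centres. Choose a smooth $1$-Lipschitz function $u$ on $\Sigma$ that differs from $\operatorname{dist}\big(f(\cdot),U\big)$ by less than $1$. Put $P_t:=\{u\le t\}$ and $A(t):=\operatorname{Area}P_t$. It suffices to bound $A(2)$. We first show that, for regular values $t\ge2$,
$$A(t)\le\operatorname{Length}\partial P_t+Cke^{3t}.\tag{4.2.3}$$

Add to $P_t$ all discs in $\Sigma$ bounded by components of $\partial P_t$. This does not decrease the area or increase the boundary. Let $R$ be a component of the result. If $R$ is a disc, then $\operatorname{Area}R\le\operatorname{Length}\partial R$. Otherwise $R$ has essential boundary, and $\pi_1R$ is carried by one component of $P_t$.

In the latter case, lift $R$ to the cover of $\Sigma$ with group $\pi_1R$. The convex core of this cover has area $2\pi|\chi(R)|$. Let $\rho$ be the distance from the core. The field $\tanh\rho\,\nabla\rho$ has norm at most $1$, vanishes on the core, and has divergence $1$ outside it. Hence
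$$\operatorname{Area}R\le\operatorname{Length}\partial R+2\pi|\chi(R)|.$$

It remains to bound the sum of these $|\chi(R)|$. Put $\eta:=\min(\varepsilon,1)/4$ and take a maximal $\eta$-separated set in $M$. Let $W$ be the union of the $\eta$-balls about those of its points that lie within $t+2$ of $U$. Then $f(P_t)\subset W$. By volume comparison, there are $O(ke^{3t})$ such balls, and each meets $O(1)$ others. The balls are convex. So the fundamental groups of the components of $W$ have $O(ke^{3t})$ generators in total.

Fix a component of $W$, and let $H\subset\pi_1M=\pi_1\Sigma$ be the image of its fundamental group. The nondisc surfaces $R$ associated with this component lift to disjoint subsurfaces with essential boundary in the cover $\Sigma_H$. If there are any, then
$$\sum|\chi(R)|\le-\chi(\Sigma_H)\le\operatorname{rank}H.$$
Summing over the components of $W$ gives (4.2.3).

By the coarea formula, $A'(t)\ge A(t)-Cke^{3t}$ for almost every $t\ge2$. The function $A$ is nondecreasing and less than $4\pi g$. Multiplying by $e^{-t}$ and integrating, we get
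$$A(2)\lesssim ge^{-t}+ke^{2t}\qquad\text{for }t\ge2.$$
This is trivially true for $t<2$ as well. Take $e^{3t}=g/k$. ∎

**Proof of Theorem 4.2.1.** Take a maximal $\frac12$-separated set in $M$. Let $m_1\ge m_2\ge\dots$ be the $\nu$-measures of the unit balls about its points. These balls have bounded overlap, so Lemma 4.2.2 gives
$$km_k\le m_1+\dots+m_k\lesssim g^{2/3}k^{1/3}.$$
By Lemma 4.1.2 with $\delta:=\min(\varepsilon,1)/2$,
$$|\sigma\cdot\sigma|\lesssim\int\nu\big(B(p,\delta)\big)\,d\nu(p)\le\sum_km_k^2\lesssim g^{4/3}\sum_kk^{-4/3}.\qquad∎$$

## 5. Appendix: fillings of bounded density

This appendix proves Lemma 4.1.6. We average a cycle over a torus of isometries and then fill the average by an explicit formula.

### 5.1. Averaging and invariant chains

**Lemma 5.1.1.** *Let $T$ be a flat torus of dimension at most $3$ and let $I$ be an interval or a point. Let $c$ be a $1$-cycle in the Riemannian product $T\times I$, and let $\bar c$ be its average over $T$. Then $\bar c-c=\partial u$ for a chain $u$ such that*
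$$\mu_u(B\times I)\lesssim\operatorname{diam}(B)\,\mathbf M(c)$$
*for every Borel set $B\subset T$.*

**Proof.** A reduced basis of its lattice identifies $T$ with an orthogonal product of circles, by a uniformly bi-Lipschitz group isomorphism. So we may assume that $T$ is such a product.

Let $\tau_t$, $t\in[0,1]$, be the action of one circle factor. The chain $\int_0^1\tau_*([0,t]\times c)\,dt$ has boundary $\int_0^1(\tau_t)_*c\,dt-c$. An orbit meets $B\times I$ in length at most $2\operatorname{diam}B$. So this chain satisfies the required estimate. Averaging does not increase mass, and we can treat the circle factors one after another. ∎

**5.1.2.** Since $s$ is $\pi$-Lipschitz, it varies by a bounded factor on a $\hat{\mathbf g}$-ball of radius $1$. Such a ball therefore has $\mathbf g$-diameter $O(s)$ and $\hat{\mathbf g}$-volume $O(1)$.

Suppose that $Y$ is as in (4.1.4) or is a flat product $T^2\times\mathbb R$. Denote by $|\cdot|_r$ the norm on $\mathbb R^2$ given by the level $T_r$. For a $1$-form $\omega$, let $\bar\omega_r\in(\mathbb R^2)^*$ be the average of its restriction to $T_r$.

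Let $\bar c$ be a torus-invariant $1$-cycle supported away from the axes. It vanishes on the exact forms $\phi(r)\,dr$. So it is given by an $\mathbb R^2$-valued measure $v$ in the variable $r$:
$$\bar c(\omega)=\int\bar\omega_r(dv).$$
Its $\hat{\mathbf g}$-mass is $\int s^{-1}|dv|_r$.

**Lemma 5.1.3.** *Let $V(r)\in\mathbb R^2$ be a function of bounded variation with bounded support and with $dV=v$. Suppose that $V$ is a multiple of $\partial_\varphi$ near the axes, if there are any. Then $\bar c$ bounds a chain of density at most*
$$C\sup_r\frac{s\,|V(r)|_r}{\operatorname{Area}T_r}.$$

**Proof.** Let $u$ be the $2$-vector field $V\wedge\partial_r/\operatorname{Area}T_r$, multiplied by the volume measure of $\mathbf g$. Integration by parts gives
$$u(d\omega)=-\int(\partial_r\bar\omega_r)(V)\,dr=\int\bar\omega_r(dV)=\bar c(\omega).$$
There are no boundary terms, because $\partial_\varphi$ vanishes on the axes.

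Passing to $\hat{\mathbf g}$ multiplies areas by $s^{-2}$ and volumes by $s^{-3}$. So the $\hat{\mathbf g}$-mass measure of $u$ is $s|V|_r/\operatorname{Area}T_r$ times the $\hat{\mathbf g}$-volume. Now apply 5.1.2. ∎

### 5.2. Proof of Lemma 4.1.6

Let $c$ be a null-homologous $1$-cycle of $\hat{\mathbf g}$-mass $L$.

**5.2.1. Noncyclic groups.** We can lift $c$ to a cover of degree at most $6$, fill it there, project the filling, and divide by the degree. So we may assume that $E$ consists of translations. We scale so that $s=1$.

By Lemma 5.1.1, it suffices to fill the average $\bar c$. In rank $3$, an invariant null-homologous cycle is zero. In rank $2$, we have $Y=T^2\times\mathbb R$ with $\operatorname{Area}T^2\ge\sqrt3/2$, and $v(\mathbb R)=0$. Lemma 5.1.3 applies to $V(r):=v\big((-\infty,r]\big)$, which has norm at most $L$.

**5.2.2. Cyclic groups: cutting into shells.** Consider the intervals of $r$ on which $2^jl\le a\le2^{j+1}l$, for $j\ge0$. In the loxodromic case, take only those $j$ with $2^{j+1}l\le1/2$; each gives two intervals. An interval with index $j$ has length at least $2^jl$. By (4.1.5), $s$ varies on it by a factor of at most $2$.

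Let $m$ be the $\mathbf g$-mass of $c$ over such an interval. By slicing, the interval contains a level $r$ at which the slice of $c$ has mass at most $m/(2^jl)$. The slice is a signed measure on $T_r$ of total weight zero, and
$$\operatorname{diam}T_r\le\pi a+l\lesssim2^jl.$$
So the slice bounds a $1$-chain in $T_r$ of $\mathbf g$-mass $O(m)$.

Cut $c$ at these levels and close up the pieces with these chains. This writes $c$ as a finite sum of cycles of total $\hat{\mathbf g}$-mass $O(L)$. Each of them lies in a *shell* between consecutive levels or in a *core* around an axis. On a shell, $a\ge l$, and $a$ and $s$ vary by a factor of at most $8$.

On a core, $s\asymp l$, and the radius $r_0$ of the core satisfies $r_0\asymp l$. With $r$ measured from the axis, the map
$$(r,\varphi,z)\mapsto\big(r_0^{-1}re^{\sqrt{-1}(\varphi-\theta z/l)},\ z/l\big)$$
is uniformly bi-Lipschitz from the core, with the metric $\hat{\mathbf g}$, to the standard $D^2\times\mathbb R/\mathbb Z$. Contract $D^2$ linearly to a boundary point. This moves the cycle in the core to a cycle of $\hat{\mathbf g}$-mass $O(L)$ in the adjacent shell, across a chain of $\hat{\mathbf g}$-mass $O(L)$.

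On a shell, $\hat{\mathbf g}$ is uniformly bi-Lipschitz to a product metric on $T\times I$. The intrinsic distance in $T_r$ is at most $\pi/2$ times the distance in $Y$. So, by 5.1.2, the part of a unit $\hat{\mathbf g}$-ball inside the shell projects to a set of bounded diameter in $T$.

Apply Lemma 5.1.1 in each shell and add the results. We see that $c$ differs from an invariant cycle $\bar c$ by the boundary of a chain of density $O(L)$. The measure $v=(v_\varphi,v_z)$ of $\bar c$ is supported in $\{a\ge l\}$ and satisfies
$$\int\frac{a\,|dv_\varphi|+|dv_z|}{s}\lesssim L.\tag{5.2.3}$$
The total weight of $v_z$ is $\bar c(dz)=0$, since $c$ is null-homologous.

**5.2.4. Cyclic groups: filling the average.** We push the $\varphi$-component towards the nearest axis and the $z$-component away from it. Put $r_*:=\infty$ in the parabolic case and $r_*:=\pi/2$ in the loxodromic case. Define
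$$V_z(r):=v_z\big([0,r]\big),\qquad V_\varphi(r):=\begin{cases}-v_\varphi\big((r,r_*]\big)&\text{if }r<r_*,\\ \phantom{-}v_\varphi\big((r_*,r]\big)&\text{if }r\ge r_*.\end{cases}$$
Then $V$ satisfies the hypotheses of Lemma 5.1.3.

For $r\ge r_*$, we also have $V_z(r)=-v_z\big((r,\pi]\big)$. So $V_z(r)$ always involves only levels where $a$ is at most $a(r)$. On the other hand, $V_\varphi(r)$ involves only levels where $a$ is at least $a(r)$. The monotonicity in (4.1.5), together with (5.2.3), gives
$$|V_z|\lesssim Ls,\qquad a|V_\varphi|\lesssim Ls.$$
Where $a\ge l$, the last inequality in (4.1.5) now yields
$$\frac{s\,|V|_r}{\operatorname{Area}T_r}\lesssim\frac{Ls^2}{al}\lesssim L.$$

Where $a<l$, we have $V_z=0$ and $s\lesssim l$. Moreover, $|V_\varphi|\lesssim L$, because $s/a\le1+\pi$ on the support of $v$. So the same bound holds there. Lemma 5.1.3 completes the proof. ∎

## 6. References

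[ACh] S. Anan′in, P. V. Chiovetto, *A couple of real hyperbolic disc bundles over surfaces,* arXiv:1609.02206.

[AGG] S. Anan′in, C. H. Grossi, N. Gusevskii, *Complex hyperbolic structures on disc bundles over surfaces,* Int. Math. Res. Not. (2011), no. 19, 4295–4375.

[BDu] J. F. Brock, N. M. Dunfield, *Norms on the cohomology of hyperbolic 3-manifolds,* arXiv:1510.06292.

[Bel] I. Belegradek, *Intersections in hyperbolic manifolds,* Geom. Topol. **2** (1998), 117–144.

[Buc] G. Buck, *Four-thirds power law for knots and links,* Nature **392** (1998), 238–239.

[CKS] J. Cantarella, R. B. Kusner, J. M. Sullivan, *Tight knot values deviate from linear relations,* Nature **392** (1998), 237–238.

[DTh] B. Deroin, N. Tholozan, *Dominating surface group representations by Fuchsian ones,* Int. Math. Res. Not. (2016), no. 13, 4145–4166.

[Fed] H. Federer, *Geometric measure theory,* Springer, 1969.

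[GLT] M. Gromov, H. B. Lawson Jr., W. Thurston, *Hyperbolic 4-manifolds and conformally flat 3-manifolds,* Publ. Math. IHÉS **68** (1988), 27–45.

[Gro] M. Gromov, *Volume and bounded cohomology,* Publ. Math. IHÉS **56** (1982), 5–99.

[GTh] M. Gromov, W. Thurston, *Pinching constants for hyperbolic manifolds,* Invent. Math. **89** (1987), 1–12.

[Ho] S. L. Ho, *On conformally flat circle bundles over surfaces,* arXiv:1412.5824.

[Jor] T. Jørgensen, *On cyclic groups of Möbius transformations,* Math. Scand. **33** (1973), 250–260.

[Kap] M. Kapovich, *Intersection pairing on hyperbolic 4-manifolds,* MSRI preprint (1992), arXiv:2510.16848.

[Kui] N. H. Kuiper, *Hyperbolic 4-manifolds and tesselations,* Publ. Math. IHÉS **68** (1988), 47–76.

[Luo] F. Luo, *Constructing conformally flat structures on some Seifert fibred 3-manifolds,* Math. Ann. **294** (1992), 449–458.

[MQu] V. Mathai, D. Quillen, *Superconnections, Thom classes, and equivariant differential forms,* Topology **25** (1986), 85–110.

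[Rat] J. G. Ratcliffe, *Foundations of hyperbolic manifolds,* 2nd ed., Springer, 2006.
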